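\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{Res}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Per}{\mathcal P}
\newcommand{\I}{\mathcal I}
\title{Sharp isoperimetric inequalities from the volume of balls and applications to the isoperimetric profile of non-compact Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\sc abstract}. On a Riemannian manifold with Ricci curvature bounded below, we prove the sharp lower bound for the perimeter of a set in terms of its volume and of the least volume of a ball of radius $R$ centered in it. Neither the manifold nor the set is assumed to be bounded. The inequality contains those of L\'evy--Gromov, E.~Milman and Brendle. For non-compact manifolds of nonnegative Ricci curvature, we deduce the optimal lower bound for the isoperimetric profile under an arbitrary lower bound on the volume growth. We compute the best constant for every polynomial growth rate, and we obtain a sharp form of the Calabi--Yau volume estimate.

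\bigskip
\centerline{{\bf AMS subject classification:} 49Q20, 53C21, 49Q22.}
\tableofcontents

\section{Introduction}\label{S1}
A lower bound on the Ricci curvature and a lower bound on the volume of balls together imply an isoperimetric inequality. We determine the best one. For a manifold of diameter $R$, the optimal inequality can be obtained by cutting the manifold into geodesic segments, on each of which the given set has the same proportion. In a non-compact manifold such segments can be arbitrarily long, and the resulting estimate degenerates.

We show that it is enough to cut a suitable region around the set. We choose this region by a variational problem, and it then contains a ball whose radius is at least the length of any of its segments. So the volume of balls controls the length of the segments, and takes over the role of the diameter.

\subsection{Isoperimetric profile and volume of balls}
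The proofs work equally well with a density, so we adopt the following setting.

\begin{Def}
A \textbf{weighted manifold} is a Riemannian manifold $(M^n,g)$, $n\ge2$, in which any two points are joined by a minimizing geodesic, together with a measure $V=e^{-U}\mathrm{vol}_g$. Here $U$ is smooth, and bounded sets are assumed to have finite measure. For $K\in\R$ and $N\in[n,\infty]$, we say that $M$ satisfies $CD(K,N)$ if
\[
Ric+\mathrm{Hess}\,U-\frac{dU\otimes dU}{N-n}\ge Kg .
\]
When $N=n$, we require $U$ to be constant and omit the last term.
\end{Def}

A complete manifold with $Ric\ge Kg$ satisfies $CD(K,n)$, and an open convex subset of $\R^n$ satisfies $CD(0,n)$.

\begin{Def}
The \textbf{perimeter} $\Per(E)$ of a set of finite measure is the infimum of $\liminf_j\int|\nabla\phi_j|\,dV$ over all sequences of locally Lipschitz functions $\phi_j\to\mathbf 1_E$ in $L^1(V)$. The \textbf{isoperimetric profile} and the \textbf{growth function} of $M$ are
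\[
I_M(v)=\inf\{\Per(E):V(E)=v\},\qquad w_M(R)=\inf_{x\in M}V(B(x,R)).
\]
\end{Def}

On a complete manifold this is the usual perimeter \cite{MPPP}.

Nardulli \cite{Nar} says that a complete manifold has \emph{bounded geometry} if $Ric\ge(n-1)k$ and $w_M(1)\ge v_0>0$. Assuming also that the limits at infinity are smooth, he proved that $I_M(v)$ is achieved once finitely many limit manifolds are added to $M$. The smoothness assumption was removed in \cite{AFP,ANP}. This theory starts from the inequality $I_M(v)\ge c\,v^{(n-1)/n}$ for $v\le\bar v$, with non-sharp constants $c,\bar v$ depending on $n,k,v_0$ \cite{Heb}. Its counterpart at large scales is the inequality of Coulhon and Saloff-Coste \cite{CSC}: if $Ric\ge0$ and $w_M(R)\ge2v$, then $I_M(v)\ge c(n)v/R$. See \cite{LRV} for convex bodies.

Sharp results are known in three limiting situations.
\begin{itemize}
\item \emph{The ball is the whole space.} This is the L\'evy--Gromov inequality \cite{Gro}, and its extension by E.~Milman \cite{Mil} to all bounds on curvature, dimension and diameter. Proofs by localization are due to Klartag \cite{Kla} and to Cavalletti and Mondino \cite{CM1}.
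\item \emph{The radius is infinite and the growth is maximal.} If $Ric\ge0$ and $w_M(R)\ge\theta R^n$ for all $R$, then $I_M(v)\ge n\theta^{1/n}v^{(n-1)/n}$. This is due to Agostiniani, Fogagnolo and Mazzieri \cite{AFM} for $n=3$ and to Brendle \cite{Bre} for all $n$. See also \cite{BK,APPS2,CMa}, and \cite{Han} for $CD(0,\infty)$ spaces of exponential growth.
\item \emph{The volume tends to zero.} The exact asymptotics of $I_M$ were found in \cite{APPS2}.
\end{itemize}
For linear growth, the limit of $I_M$ at infinity is studied in \cite{AP}. As far as we know, no sharp inequality was available for balls of finite radius in a non-compact manifold, or for growth of order $R^d$ with $1<d<n$.

\subsection{Main results}
We first recall the one-dimensional models.

\begin{Def}
A $CD(K,N)$ \textbf{needle} is a probability measure $h\,dt$ on an open interval, where $h$ is smooth and positive and
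\[
-(\log h)''\ge K+\frac{((\log h)')^2}{N-1}.
\]
For $0<\tau<1$, let $\I_{K,N,R}(\tau)$ be the infimum of the perimeters of sets of measure $\tau$ in $CD(K,N)$ needles of length at most $R$.
\end{Def}

This is the model profile computed in \cite{Mil}; see also \cite{CM1}. We derive what we need about it in Lemma \ref{oned}.

\begin{Res}[Main: sharp isoperimetric inequality]\label{Main}
Let $M$ satisfy $CD(K,N)$, and let $R,w>0$. Let $E\subset M$ be a measurable set such that $0<V(E)<w$ and $V(B(x,R))\ge w$ for every $x\in E$. Then
\begin{equation}\label{main}
\frac{\Per(E)}{w}\ \ge\ \I_{K,N,R}\Big(\frac{V(E)}{w}\Big).
\end{equation}
\end{Res}

\paragraph{Remark:} If $\mathrm{diam}\,M\le R$, we can take $w=V(M)$, and \eqref{main} is Milman's inequality. That inequality is sharp for all values of the parameters \cite{Mil}, so $\I_{K,N,R}$ cannot be increased at any point. Only balls centered in $E$ are involved, so $M$ may collapse at infinity.

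\medskip
Theorem \ref{Main} follows from a decomposition which applies to functions as well as to sets.

\begin{Res}[Main: decomposition into short needles]\label{Short}
Let $M$ satisfy $CD(K,N)$, and let $R,w>0$. Let $\phi\ge0$ be a bounded measurable function with bounded support and positive integral. Assume that $V(B(x,R))\ge w$ whenever $\phi(x)>0$, and put $c=\frac1w\int\phi\,dV$. Then there are a measurable set $T\subset M$ and a disintegration $V|_T=\int\mu_\alpha\,d\nu(\alpha)$ such that
\begin{enumerate}[(I):]
\item for almost every $\alpha$, the measure $\mu_\alpha$ is a $CD(K,N)$ needle on a minimizing geodesic of length at most $R$;
\item $\int\phi\,d\mu_\alpha=c$ for almost every $\alpha$;
\item $\phi\le c$ almost everywhere outside $T$.
\end{enumerate}
\end{Res}

\paragraph{Remark:} The closest earlier arguments are those of Cavalletti and Mondino \cite{CM2} and of Cavalletti and Manini \cite{CMa}. They transport a set onto a fixed ball much larger than the set, and the length of their needles depends on the diameter of the set. The new step here is to leave the target free, subject to an upper bound on its density. Transport problems with such a constraint have been studied for other purposes, for instance in \cite{CaMc,DMSV}.

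\begin{Cor}[L\'evy--Gromov--Milman in bounded geometry]\label{CorBG}
Let $M^n$ be complete, with $Ric\ge(n-1)k$ and $w_M(1)\ge v_0>0$. Then
\[
I_M(v)\ge v_0\,\I_{(n-1)k,\,n,\,1}(v/v_0)\qquad\text{for all }0<v<v_0 .
\]
\end{Cor}

\begin{Cor}[Dimension-free inequalities]\label{CorFree}
Let $M$ satisfy $CD(0,\infty)$. If $E,R,w$ are as in Theorem \ref{Main}, then
\begin{equation}\label{log}
\Per(E)\ge\frac{V(E)}{R}\log\frac{w}{V(E)} .
\end{equation}
If $\phi$ is Lipschitz with bounded support, and $V(B(x,R))\ge w$ whenever $\phi(x)\ne0$, then
\begin{equation}\label{nash}
\int\phi^2dV\le\frac{R^2}{\pi^2}\int|\nabla\phi|^2dV+\frac1w\Big(\int|\phi|\,dV\Big)^2 .
\end{equation}
\end{Cor}

Inequality \eqref{nash} is a non-compact form of the Payne--Weinberger inequality. On the real line, with $w=2R$, it is an equality for $\phi=(1+\cos(\pi t/R))\mathbf 1_{[-R,R]}$.

We now turn to large volumes. For $N<\infty$, put $C(N,1)=1$ and $C(N,N)=N$. For $1<d<N$, put
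\[
C(N,d)=N\Big(\frac{d(N-1)}{N-d}\Big)^{\frac{N-1}N}\Big(\frac{N-d}{N(d-1)}\Big)^{\frac{d-1}d}\ \max_{x>0}\frac{x}{\big((1+x)^N-1\big)^{1/d}} .
\]

\begin{Res}[Every polynomial growth rate]\label{Poly}
Let $M$ satisfy $CD(0,N)$ with $N<\infty$. Let $1\le d\le N$, $\theta>0$ and $R_0\ge0$. If $w_M(R)\ge\theta R^d$ for all $R\ge R_0$, then
\begin{equation}\label{poly}
I_M(v)\ge C(N,d)\,\theta^{1/d}\,v^{\frac{d-1}d}\qquad\text{for all }v>0\text{ with }v\ge\tfrac12\theta R_0^d .
\end{equation}
Moreover, $C(N,d)\ge d/e$. If $\theta_d=\liminf_{R\to\infty}w_M(R)/R^d$ is positive and finite, then
\begin{equation}\label{twosided}
C(N,d)\,\theta_d^{1/d}\le\liminf_{v\to\infty}\frac{I_M(v)}{v^{(d-1)/d}}\le d\,\theta_d^{1/d}.
\end{equation}
\end{Res}

\paragraph{Remark:} The case $d=N$ is Brendle's inequality. Products of $\R^d$ with a closed manifold suggest that the best constant should be $d$. Theorem \ref{Opt} shows that it is $C(N,d)$, which can be smaller. For example, for $3$-manifolds of at least quadratic growth it is
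\[
C(3,2)=2^{4/3}\big(2\sqrt3-3\big)^{1/2}=1.716\ldots
\]

For an arbitrary growth function, the models are \emph{truncated cones}: half-lines $[0,\infty)$ with density proportional to $(a+t)^{n-1}$, together with the limiting case of constant density. We index them by $\alpha,\beta\ge0$, not both zero. The measure $V_{\alpha,\beta}(R)$ of $[0,R]$ and the perimeter $I_{\alpha,\beta}(v)$ of the initial interval of measure $v$ are given by
\[
I_{\alpha,\beta}(v)=(\alpha+\beta v)^{\frac{n-1}n},\qquad\int_0^{V_{\alpha,\beta}(R)}\frac{dv}{I_{\alpha,\beta}(v)}=R .
\]

\begin{Res}[Arbitrary growth]\label{Arb}
Let $M^n$ be complete and non-compact, with $Ric\ge0$ and $w_M(1)>0$. If $I_{\alpha,\beta}\ge I_M$ on $(0,\infty)$, then $V_{\alpha,\beta}\ge w_M$ on $(0,\infty)$. Consequently, for every function $w\le w_M$ and every $v>0$,
\begin{equation}\label{arb}
I_M(v)\ge\inf\{I_{\alpha,\beta}(v):\ V_{\alpha,\beta}\ge w\}.
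\end{equation}
\end{Res}

By the Bishop--Gromov inequality, $w_M(R)/R^n$ is nonincreasing when $Ric\ge0$. The theorem of Calabi and Yau \cite{Yau}, that the growth is at least linear, turns out to be a monotonicity statement too.

\begin{Cor}[Sharp Calabi--Yau estimate]\label{CorCY}
If $M$ is complete and non-compact with $Ric\ge0$, then $w_M(R)/R$ is nondecreasing.
\end{Cor}

The bounds \eqref{poly} and \eqref{arb} are optimal already for unweighted manifolds of nonnegative sectional curvature.

\begin{Res}[Optimality]\label{Opt}
Let $n\ge2$. In each of the following cases there is a complete rotationally symmetric manifold $M$, diffeomorphic to $\R^n$ and of nonnegative sectional curvature, with the stated properties.
\begin{enumerate}[(I):]
\item Given $1\le d<n$ and $\theta>0$:
\[
\liminf_{R\to\infty}\frac{w_M(R)}{R^d}=\theta,\qquad\liminf_{v\to\infty}\frac{I_M(v)}{v^{(d-1)/d}}=C(n,d)\,\theta^{1/d}.
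\]
\item Given $\alpha,\beta,v,R_0,\eta>0$: for some $\lambda>0$,
\[
w_M\ge(1-\eta)\lambda V_{\alpha,\beta}\ \text{ on }[R_0,\infty),\qquad I_M(\lambda v)\le(1+\eta)\lambda I_{\alpha,\beta}(v).
\]
\end{enumerate}
\end{Res}

\paragraph{Remark:} The factor $\lambda$ in (II) is small. Thus \eqref{main} and \eqref{arb} are optimal among inequalities that are unchanged when the measure is multiplied by a constant. We do not claim that Corollary \ref{CorBG} is optimal for each fixed $v_0$. There is no such restriction in (I), where $\theta$ is arbitrary. In those examples $w_M(R)/R^d$ oscillates when $d>1$, and we do not determine the best constant under the further assumption that it converges. We do not treat the equality cases.

\subsection{Plan of the article}
\begin{enumerate}
\item Section \ref{S2} contains the proofs of Theorems \ref{Short} and \ref{Main}.
\item In Section \ref{S3} we solve the one-dimensional problem for $K=0$, and deduce Theorems \ref{Poly} and \ref{Arb} and Corollaries \ref{CorFree} and \ref{CorCY}.
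\item The examples of Theorem \ref{Opt} are constructed in the Appendix.
\end{enumerate}

\section{Proof of Theorems \ref{Main} and \ref{Short}}\label{S2}
We transport the mass $\phi\,dV$, as cheaply as possible, to a measure whose density is at most $c$. The cost is the distance. The Kantorovich potential can be taken nonnegative, and the target has density exactly $c$ where the potential is positive. That region therefore has volume at most $w$. Since the potential is $1$-Lipschitz, the hypothesis on balls prevents it from exceeding $R$. The needles are the segments on which it has slope one, so they have length at most $R$.

\subsection{The localization theorem}
Let $u$ be $1$-Lipschitz. A point $y$ is a \emph{strain point} of $u$ if there are $x,z\in M$ with
\[
u(y)-u(x)=d(x,y)>0,\qquad u(z)-u(y)=d(y,z)>0 .
\]
The set $T_u$ of strain points is partitioned into the relative interiors of the \emph{transport rays}. These are minimizing geodesics along which $u$ increases at unit speed. We use Klartag's localization theorem in the following form.

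\begin{Thm}[{\cite[Theorems 1.4 and 1.5]{Kla}}]\label{Klartag}
Let $M$ satisfy $CD(K,N)$. Let $f\in L^1(V)$ have bounded support and zero integral. Let $u$ be any maximizer of $\int fu\,dV$ among $1$-Lipschitz functions. Then $f=0$ almost everywhere outside $T_u$, and there is a disintegration $V|_{T_u}=\int\mu_\alpha\,d\nu(\alpha)$ with the following property. For almost every $\alpha$, the measure $\mu_\alpha$ is carried by a transport ray, its density satisfies the differential inequality of a $CD(K,N)$ needle, and $\int f\,d\mu_\alpha=0$.
\end{Thm}

When $V(T_u)<\infty$, almost every $\mu_\alpha$ is finite. We then modify $\nu$ so that the $\mu_\alpha$ are probability measures.

\subsection{Proof of Theorem \ref{Short}}
\begin{Lem}\label{potential}
Under the hypotheses of Theorem \ref{Short}, there are a measurable function $\rho:M\to[0,1]$ with bounded support and $\int\rho\,dV=w$, and a $1$-Lipschitz function $u$, such that
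\begin{enumerate}[(i):]
\item $u$ maximizes $\int(\phi-c\rho)u\,dV$ among $1$-Lipschitz functions;
\item $0\le u\le R$;
\item $\rho=1$ almost everywhere on $\{u>0\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $S=\{\phi>0\}$ and $\Omega=\bigcup_{x\in S}B(x,R)$. The set $\Omega$ is open and bounded, and $w\le V(\Omega)<\infty$. Fix $o\in M$ and put
\begin{align*}
\mathcal K&=\Big\{\rho\in L^\infty(\Omega):\ 0\le\rho\le1,\ \int\rho\,dV=w\Big\},\\
\mathcal L&=\{u:M\to\R:\ u\text{ is $1$-Lipschitz},\ u(o)=0\}.
\end{align*}
Elements of $\mathcal K$ are extended by zero outside $\Omega$. Both sets are convex and nonempty. The first is weak-$*$ compact, and the second is compact for locally uniform convergence. The function
\[
\Psi(\rho,u)=\int_\Omega(\phi-c\rho)\,u\,dV
\]
is affine and continuous in each variable. Continuity in $u$ follows from dominated convergence, because $|u|\le d(o,\cdot)$ is bounded on $\Omega$. By the minimax theorem \cite{Sion}, $\Psi$ has a saddle point $(\rho,u_0)$:
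\begin{equation}\label{saddle}
\Psi(\rho,u')\le\Psi(\rho,u_0)\le\Psi(\rho',u_0)\qquad\text{for all }\rho'\in\mathcal K,\ u'\in\mathcal L .
\end{equation}
Since $\int(\phi-c\rho')\,dV=0$ for every $\rho'\in\mathcal K$, adding a constant to $u'$ or $u_0$ does not affect \eqref{saddle}. We therefore drop the normalization at $o$.

The function $u_0$ is bounded on $\Omega$, and $0<w\le V(\Omega)$. So the number
\[
s_0=\sup\{s:\ V(\Omega\cap\{u_0>s\})\ge w\}
\]
is finite. After subtracting it from $u_0$, we may assume that $s_0=0$. Then
\[
V(\Omega\cap\{u_0>0\})\le w\le V(\Omega\cap\{u_0\ge0\}).
\]
Hence some $\rho'\in\mathcal K$ equals $1$ on $\Omega\cap\{u_0>0\}$ and $0$ on $\{u_0<0\}$. The second inequality in \eqref{saddle} gives
\[
\int_\Omega\rho\,u_0\,dV\ge\int_\Omega\rho'u_0\,dV=\int_\Omega u_0^+\,dV .
\]
As $0\le\rho\le1$, it follows that, almost everywhere,
\begin{equation}\label{bath}
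\rho=1\ \text{ on }\Omega\cap\{u_0>0\},\qquad\rho=0\ \text{ on }\{u_0<0\}.
\end{equation}

Let $x\in S$. The ball $B(x,R)$ has measure at least $w$ and is contained in $\Omega\cap\{u_0>u_0(x)-R\}$. By the definition of $s_0$, this gives
\begin{equation}\label{height}
u_0\le R\quad\text{on }S .
\end{equation}
Now define
\[
u(y)=\sup_{x\in S}\big(u_0(x)-d(x,y)\big)^+ .
\]
This function is $1$-Lipschitz, and (ii) follows from \eqref{height}. Since $u_0$ is $1$-Lipschitz, we have $u\le u_0^+$ on $M$, with equality on $S$. If $u(y)>0$, then $u_0(y)>0$, and $d(x,y)<R$ for some $x\in S$. Thus $y\in\Omega\cap\{u_0>0\}$, and (iii) follows from \eqref{bath}.

Finally, put $f=\phi-c\rho$. By \eqref{bath}, $f\ge0$ almost everywhere on $\{u_0<0\}$, so $\int fu_0\,dV\le\int fu_0^+\,dV$. Outside $S$ we have $f\le0$ and $u\le u_0^+$, while $u=u_0^+$ on $S$. So $\int fu_0^+\,dV\le\int fu\,dV$. Together with the first inequality in \eqref{saddle}, this proves (i).
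\end{proof}

\begin{proof}[Proof of Theorem \ref{Short}]
Take $\rho$ and $u$ from Lemma \ref{potential}. Apply Theorem \ref{Klartag} to $f=\phi-c\rho$ and $u$, and put $T=T_u$. Since $u\ge0$, every strain point lies in $\{u>0\}$. Hence $\rho=1$ almost everywhere on $T$. In particular $V(T)\le w$, so we may take the $\mu_\alpha$ to be probability measures.

Along a transport ray $u$ increases at unit speed, and $0\le u\le R$. This gives (I). For almost every $\alpha$ we have $f=\phi-c$ almost everywhere for $\mu_\alpha$, and $\int f\,d\mu_\alpha=0$. This gives (II). Almost everywhere outside $T$ we have $f=0$, so $\phi=c\rho\le c$. This gives (III).
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
\begin{proof}
We may assume that $\Per(E)<\infty$. Put $\tau=V(E)/w\in(0,1)$.

Suppose first that $E$ is bounded. Apply Theorem \ref{Short} to $\phi=\mathbf 1_E$, so that $c=\tau$. By (III), $E\subset T$ up to a null set. By (II), $\mu_\alpha(E)=\tau$ for almost every $\alpha$. Hence the total mass of $\nu$ is $V(E)/\tau=w$.

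Choose locally Lipschitz functions $\phi_j$ such that
\[
\int|\nabla\phi_j|\,dV\to\Per(E),\qquad\sum_j\|\phi_j-\mathbf 1_E\|_{L^1(V)}<\infty .
\]
For almost every $\alpha$, the functions $\phi_j$ converge to $\mathbf 1_E$ in $L^1(\mu_\alpha)$, and their derivatives along the needle are bounded by $|\nabla\phi_j|$ almost everywhere. So $\liminf_j\int|\nabla\phi_j|\,d\mu_\alpha$ is at least the perimeter of $E$ in the needle. By (I), that perimeter is at least $\I_{K,N,R}(\tau)$. Fatou's lemma gives
\[
\Per(E)\ge\int\liminf_j\Big(\int|\nabla\phi_j|\,d\mu_\alpha\Big)d\nu(\alpha)\ge w\,\I_{K,N,R}(\tau).
\]

For general $E$, fix $o\in M$, and put $E_r=E\cap B(o,r)$ and $v(r)=V(E_r)$. By the coarea formula, $\Per(E_r)\le\Per(E)+v'(r)$ for almost every $r$. Since $v'$ is integrable, there are radii $r_j\to\infty$ with $\limsup_j\Per(E_{r_j})\le\Per(E)$. The bounded case applies to $E_{r_j}$, with $w_j=v(r_j)/\tau\le w$ in place of $w$. It gives $\Per(E_{r_j})\ge w_j\,\I_{K,N,R}(\tau)$. As $w_j\to w$, the theorem follows.
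\end{proof}

Corollary \ref{CorBG} is the case $R=1$, $w=v_0$.

\section{Applications in nonnegative curvature}\label{S3}
\subsection{The one-dimensional problem}
Write $\I_N=\I_{0,N,1}$. By scaling, $\I_{0,N,R}=\I_N/R$. For $N<\infty$ and $x>0$, put
\[
m=N-1,\qquad\Phi(x)=(1+x)^N-1,\qquad\tau_*(x)=\frac m{(1+x)^m-1}-\frac N{(1+x)^N-1}.
\]
Parts (i) and (ii) of the next lemma are known: the reduction to half-lines is due to Bobkov \cite{Bob}, and (ii) is Milman's formula \cite{Mil}. We include their short proofs.

\begin{Lem}\label{oned}
\begin{enumerate}[(i):]
\item $\I_N(\tau)\ge\tau\log(1/\tau)$ for $1<N\le\infty$ and $0<\tau<1$.
\item If $N<\infty$ and $\tau\le\frac12$, then
\begin{equation}\label{model}
\I_N(\tau)=\inf\Big\{\frac{x\,\Phi'(y)}{\Phi(x)}:\ x,y>0,\ \Phi(y)=\tau\Phi(x)\Big\}.
\end{equation}
\item The function $\tau_*$ decreases strictly from $\frac12$ to $0$. For $\tau=\tau_*(x)$, the infimum in \eqref{model} is attained at $x$. Also $\I_N(\frac12)=1$.
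\end{enumerate}
\end{Lem}

\begin{proof}
Let $h$ be a $CD(0,N)$ needle of length $D\le1$, with distribution function $H$, and put $J=h\circ H^{-1}$ on $(0,1)$. Then
\begin{equation}\label{length}
\int_0^1\frac{ds}{J(s)}=D\le1 .
\end{equation}
The function $J$ is concave, because $J'=(\log h)'\circ H^{-1}$. For $N<\infty$ the function $J^{N/m}$ is concave as well: its derivative is $N(h^{1/m})'\circ H^{-1}$, and $h^{1/m}$ is concave.

In the coordinate $s=H(t)$, a set $A$ of finite perimeter is, up to a null set, a locally finite union of intervals in $(0,1)$. Its perimeter is the sum of $J$ over its boundary points. We claim that if $A$ has measure $\tau$, then
\begin{equation}\label{half}
\Per(A)\ge\min\{J(\tau),J(1-\tau)\}.
\end{equation}
Passing to the complement, we may assume that $\tau\le\frac12$. If a boundary point lies in $[\tau,1-\tau]$, the claim follows from concavity. Otherwise, let $s$ be the largest boundary point below $\tau$ and $1-s'$ the smallest one above $1-\tau$. We put $s=0$ or $s'=0$ if there is no such point. Either $A$ or its complement avoids $(s,1-s')$, so $s+s'\ge\tau$. By concavity,
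\[
\Per(A)\ge\frac s\tau J(\tau)+\frac{s'}\tau J(1-\tau),
\]
and \eqref{half} follows. Reversing the needle exchanges $J(\tau)$ and $J(1-\tau)$, so it is enough to estimate $J(\tau)$.

(i) By concavity, $J(s)\le sJ(\tau)/\tau$ for $s\ge\tau$. So \eqref{length} gives $1\ge\frac{\tau}{J(\tau)}\log\frac1\tau$.

(ii) Let $\ell$ be the tangent line to $J^{N/m}$ at $\tau$. Then $\ell\ge J^{N/m}>0$ on $(0,1)$, and \eqref{length} gives
\begin{equation}\label{tangent}
J(\tau)\ge\ell(\tau)^{m/N}\int_0^1\ell(s)^{-m/N}ds .
\end{equation}
If $\ell$ is decreasing, we replace it by $\ell(1-s)$. This does not increase the right side, since $\tau\le\frac12$. Up to a positive factor, $\ell$ is then $1+\Phi(x)s$ for some $x>0$, or one of the limiting cases $1$ and $s$. For $\ell=1+\Phi(x)s$, the integral equals $Nx/\Phi(x)$, and $\ell(\tau)^{m/N}=(1+y)^m$ where $\Phi(y)=\tau\Phi(x)$. So the right side of \eqref{tangent} is $x\Phi'(y)/\Phi(x)$. In the two limiting cases it is the limit of this expression as $x\to0$ or $x\to\infty$.

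Conversely, the value $x\Phi'(y)/\Phi(x)$ is attained by the interval $(0,y/x)$ in the needle on $(0,1)$ with density proportional to $(1+xt)^m$.

(iii) With $1+x=e^t$, we have
\[
\frac{d\tau_*}{dt}=\frac{(N/2)^2}{\sinh^2(Nt/2)}-\frac{(m/2)^2}{\sinh^2(mt/2)}<0,
\]
because $\sinh r/r$ is increasing. The limits of $\tau_*$ at $0$ and $\infty$ are $(N-m)/2=\frac12$ and $0$. Put $z=1/(1+x)$ and
\begin{equation}\label{pq}
\begin{aligned}
p(x)&=\frac{\Phi(x)}{x\Phi'(x)}=\frac{1-z^N}{N(1-z)},\\
q(y)&=1-\frac{\Phi(y)\Phi''(y)}{\Phi'(y)^2}=\frac1N+\frac m{N(1+\Phi(y))}.
\end{aligned}
\end{equation}
Both functions decrease strictly from $1$ to $1/N$. The equation $p(x)=q(y)$ is equivalent to
\[
\Phi(y)=\frac{m-Nz+z^N}{z(1-z^m)}=\frac{m(1-z^N)-Nz(1-z^m)}{z(1-z^m)} .
\]
Dividing by $\Phi(x)=(1-z^N)/z^N$, we find that
\begin{equation}\label{crit}
p(x)=q(y)\iff\Phi(y)=\tau_*(x)\Phi(x).
\end{equation}
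Along the curve $\Phi(y)=\tau\Phi(x)$ we have
\[
\frac{d}{d\log\Phi(x)}\log\frac{x\Phi'(y)}{\Phi(x)}=p(x)-q(y).
\]
By \eqref{crit} and the monotonicity of $q$, this has the sign of $\tau-\tau_*(x)$. If $\tau<\frac12$, the minimum is therefore attained where $\tau_*(x)=\tau$. If $\tau=\frac12$, the expression increases with $x$, and its limit as $x\to0$ is $1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorFree}]
Inequality \eqref{log} follows from Theorem \ref{Main} and Lemma \ref{oned}(i).

For \eqref{nash} we may assume that $\phi\ge0$ and $\phi\not\equiv0$, and we apply Theorem \ref{Short}. For a log-concave probability measure on an interval of length at most $R$, the variance of a function is at most $R^2/\pi^2$ times the mean square of its derivative \cite{PW,FNT}. By (I) and (II),
\[
\int\phi^2d\mu_\alpha\le\frac{R^2}{\pi^2}\int|\nabla\phi|^2d\mu_\alpha+c\int\phi\,d\mu_\alpha .
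\]
By (III), $\phi^2\le c\phi$ almost everywhere outside $T$. Integrate the first inequality in $\alpha$ and the second over $M\setminus T$, and add. Since $c=\frac1w\int\phi\,dV$, the result is \eqref{nash}.
\end{proof}

\subsection{Proof of Theorem \ref{Poly}}
\begin{proof}
Let $v\ge\frac12\theta R_0^d$ and $\tau\le\frac12$. Define $R$ by $\theta R^d=v/\tau$, so that $R\ge R_0$. Theorem \ref{Main} with $w=v/\tau$ gives
\begin{equation}\label{free}
I_M(v)\ge\frac wR\,\I_N(\tau)=\frac{\I_N(\tau)}{\tau^{(d-1)/d}}\ \theta^{1/d}v^{\frac{d-1}d}.
\end{equation}
It remains to choose $\tau$. Put
\[
A(x)=\frac{x}{\Phi(x)^{1/d}},\qquad G(y)=\frac{\Phi'(y)}{\Phi(y)^{(d-1)/d}} .
\]
Then \eqref{model} reads
\begin{equation}\label{AG}
\frac{\I_N(\tau)}{\tau^{(d-1)/d}}=\inf\{A(x)G(y):\ \Phi(y)=\tau\Phi(x)\}.
\end{equation}

If $d=1$, take $\tau=\frac12$ and use $\I_N(\frac12)=1$.

If $d=N$, take $\tau=\tau_*(x)$ and let $x\to\infty$. The infimum in \eqref{AG} is attained at $x$. Moreover $G\ge N$ and $A(x)\to1$. This gives \eqref{poly}.

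Let $1<d<N$. By \eqref{pq},
\[
\frac{d\log A}{d\log\Phi}=p-\frac1d,\qquad\frac{d\log G}{d\log\Phi}=\frac1d-q .
\]
So $A$ has its maximum at the point $x_d$ where $p=1/d$, and $G$ has its minimum at the point $y_d$ where $q=1/d$. Explicitly,
\[
(1+y_d)^N=\frac{d(N-1)}{N-d},\qquad\Phi(y_d)=\frac{N(d-1)}{N-d},
\]
and therefore
\begin{equation}\label{CAG}
C(N,d)=A(x_d)\,G(y_d).
\end{equation}
Since $p(x_d)=q(y_d)$, \eqref{crit} gives $\Phi(y_d)=\tau_*(x_d)\Phi(x_d)$. Take $\tau=\tau_*(x_d)$. By Lemma \ref{oned}(iii), the infimum in \eqref{AG} is attained at $(x_d,y_d)$, so it equals $C(N,d)$. This proves \eqref{poly}.

For any $\tau\le\frac12$, the choice $y=y_d$ in \eqref{AG} shows that $\I_N(\tau)\le C(N,d)\tau^{(d-1)/d}$. With $\tau=e^{-d}$, Lemma \ref{oned}(i) then gives $C(N,d)\ge d/e$. For $d=1$ and $d=N$ this bound is obvious.

The first inequality in \eqref{twosided} follows from \eqref{poly} by letting $\theta$ increase to $\theta_d$. For the second, suppose that $I_M(v)\ge Lv^{(d-1)/d}$ for all $v\ge v_1$. Choose $r_1$ with $w_M(r_1)\ge v_1$. For $x\in M$, put $V_x(r)=V(B(x,r))$. The coarea formula gives
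\begin{equation}\label{ode}
V_x'(r)=\Per(B(x,r))\ge I_M(V_x(r))\qquad\text{for almost every }r .
\end{equation}
Hence $V_x(r)^{1/d}\ge L(r-r_1)/d$ for all $x$ and all $r\ge r_1$. So $L\le d\,\theta_d^{1/d}$.
\end{proof}

\subsection{Proof of Theorem \ref{Arb} and Corollary \ref{CorCY}}
Here $N=n$. We use the following theorem of Antonelli, Pasqualetto, Pozzetta and Semola, whose proof rests on the generalized existence theory begun in \cite{Nar}.

\begin{Thm}[\cite{APPS1}]\label{concave}
If $M^n$ is complete and non-compact, with $Ric\ge0$ and $w_M(1)>0$, then $I_M^{n/(n-1)}$ is concave on $(0,\infty)$.
\end{Thm}

A nonnegative concave function on $(0,\infty)$ is nondecreasing, so $I_M$ is nondecreasing. It is positive by Theorem \ref{Main}.

\begin{proof}[Proof of Theorem \ref{Arb}]
Suppose first that $\alpha,\beta>0$. There are then $a,b>0$ such that
\[
V_{\alpha,\beta}(t)=ab\,\Phi(t/a),\qquad I_{\alpha,\beta}(V_{\alpha,\beta}(t))=b\,\Phi'(t/a).
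\]
Indeed, take $\alpha=(nb)^{n/m}$ and $\beta=\alpha/(ab)$. Fix $R>0$, and put
\[
x=R/a,\qquad W=V_{\alpha,\beta}(R),\qquad\tau=\tau_*(x).
\]
Define $y$ by $\Phi(y)=\tau\Phi(x)$. By Lemma \ref{oned}(iii),
\[
\frac WR\,\I_n(\tau)=b\,\Phi'(y)=I_{\alpha,\beta}(\tau W).
\]
Assume that $w_M(R)>W$. By the Bishop--Gromov inequality, $w_M(R')\ge(R'/R)^nw_M(R)\ge W$ for some $R'<R$. Theorem \ref{Main} then gives
\[
I_M(\tau W)\ge\frac W{R'}\,\I_n(\tau)>I_{\alpha,\beta}(\tau W),
\]
contrary to the hypothesis. So $w_M(R)\le V_{\alpha,\beta}(R)$, that is,
\[
\int_0^{w_M(R)}\frac{dv}{I_{\alpha,\beta}(v)}\le R .
\]
If $\alpha$ or $\beta$ vanishes, apply this to $(\alpha+\varepsilon,\beta+\varepsilon)$ and use monotone convergence.

To prove \eqref{arb}, fix $v$. By Theorem \ref{concave}, $I_M^{n/(n-1)}$ has a supporting line $s\mapsto\alpha+\beta s$ at $v$. This line is positive on $(0,\infty)$, so $\alpha,\beta\ge0$ and they are not both zero. By the first part, $V_{\alpha,\beta}\ge w_M\ge w$. Also $I_{\alpha,\beta}(v)=I_M(v)$, which gives \eqref{arb}.
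\end{proof}

\begin{proof}[Proof of Corollary \ref{CorCY}]
Fix $R$. We may assume that $w_M(R)>0$, and then $w_M(1)>0$ by the Bishop--Gromov inequality. Theorem \ref{Main} and $\I_n(\frac12)=1$ give $I_M(w_M(R)/2)\ge w_M(R)/R$. Since $I_M$ is nondecreasing, \eqref{ode} gives $V_x'(r)\ge w_M(R)/R$ for every $x$ and almost every $r\ge R$. Hence, for $r\ge R$,
\[
V_x(r)\ge w_M(R)+(r-R)\frac{w_M(R)}R=\frac rR\,w_M(R).\qedhere
\]
\end{proof}

\section{Appendix: Proof of Theorem \ref{Opt}}
Let $N=n$ and $m=n-1$, and let $\sigma$ be the volume of the unit sphere $S^m$. Call $\psi:[0,\infty)\to[0,\infty)$ \emph{admissible} if it is smooth, concave and nondecreasing, and $\psi(t)=t$ near $0$. Then $dt^2+\psi(t)^2g_{S^m}$ is a complete metric on $\R^n$. Its sectional curvatures lie between $-\psi''/\psi$ and $(1-\psi'^2)/\psi^2$, so they are nonnegative. We call this manifold $M_\psi$. The ball of radius $R$ about the origin has perimeter $\sigma\psi(R)^m$ and volume
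\[
V_\psi(R)=\sigma\int_0^R\psi^m\,dt .
\]

\begin{Lem}\label{centers}
There is $c_n>0$ such that, for every admissible $\psi$, every $0<\delta<1/\pi$ and every $R>0$,
\[
w_{M_\psi}(R)\ge\min\big\{V_\psi((1-\pi\delta)R),\ c_n\delta^mR^n\big\}.
\]
\end{Lem}

\begin{proof}
Consider the ball of radius $R$ about $(t,\xi)$. We estimate distances by moving first inside the sphere $\{t\}\times S^m$ and then radially.

If $\psi(t)\le\delta R$, the ball contains the shell $[t,t+(1-\pi\delta)R)\times S^m$. Since $\psi$ is nondecreasing, this shell has volume at least $V_\psi((1-\pi\delta)R)$.

If $\psi(t)>\delta R$, the ball contains $[t,t+R/2)\times D$, where $D\subset S^m$ is the cap about $\xi$ of radius $\delta R/\psi(t)<1$. This set has volume at least $\frac R2\psi(t)^m\,\mathrm{vol}(D)\ge c_n\delta^mR^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Opt}(I)]
By Theorem \ref{Poly}, it is enough to find an admissible $\psi$ such that
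\begin{equation}\label{goal}
\liminf_{R\to\infty}\frac{V_\psi(R)}{R^d}=\theta,\qquad\liminf_{R\to\infty}\frac{\sigma\psi(R)^m}{V_\psi(R)^{(d-1)/d}}\le C(n,d)\,\theta^{1/d}.
\end{equation}
Indeed, $w_{M_\psi}\le V_\psi$. Since $d<n$, Lemma \ref{centers} with $\delta\to0$ then shows that $\liminf w_{M_\psi}(R)/R^d=\theta$.

For $d=1$, take $\psi$ eventually constant, with $\sigma\psi^m=\theta$.

Let $1<d<n$. We make the manifold resemble an extremal truncated cone at a sparse sequence of scales. With $A,G,x_d,y_d$ as in the proof of Theorem \ref{Poly}, put
\[
\gamma=\frac{d-1}m\in(0,1),\qquad\kappa=\theta A(x_d)^d,\qquad b=(n\kappa/\sigma)^{1/m}.
\]
Since $x_d$ maximizes $A$,
\begin{equation}\label{dominate}
\kappa\Phi(x)\ge\theta x^d\quad\text{for all }x>0,\quad\text{with equality at }x_d .
\end{equation}
Choose an increasing sequence $a_j$ with $a_{j+1}/a_j\to\infty$, and put
\[
\ell_j(t)=b\,a_j^\gamma\Big(1+\frac t{a_j}\Big),\qquad\chi(t)=\min\Big\{t,\ \inf_j\ell_j(t)\Big\}.
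\]
The lines $\ell_j$ have increasing intercepts and decreasing slopes. The lines $\ell_{j-1}$ and $\ell_j$ cross at
\[
t_j=\frac{a_j^\gamma-a_{j-1}^\gamma}{a_{j-1}^{\gamma-1}-a_j^{\gamma-1}}\sim a_j^\gamma a_{j-1}^{1-\gamma}.
\]
So $\varepsilon_j=t_j/a_j\to0$ and $t_{j+1}/a_j\to\infty$. For large $j$ we have $\chi=\ell_j$ on $[t_j,t_{j+1}]$.

The function $\chi$ is concave, increasing, piecewise affine and unbounded. Rounding its corners gives an admissible $\psi$ with $|\psi-\chi|\le1$. Then $\psi/\chi\to1$ and $V_\psi/V_\chi\to1$ at infinity. So it is enough to check \eqref{goal} for $\chi$.

Let $R=xa_j\in[t_j,t_{j+1}]$ with $j$ large. Since $\gamma m+1=d$, we have $\sigma\int_0^R\ell_j^m\,dt=\kappa a_j^d\Phi(x)$. As $\chi\le\ell_j$, with equality on $[t_j,R]$, this gives
\begin{equation}\label{vol}
\kappa a_j^d\big(\Phi(x)-\Phi(\varepsilon_j)\big)\le V_\chi(R)\le\kappa a_j^d\Phi(x),\qquad\sigma\chi(R)^m=\kappa a_j^{d-1}\Phi'(x).
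\end{equation}
Concavity also gives $\chi(t)\ge t\chi(R)/R$ on $[0,R]$, and so
\[
V_\chi(R)\ge\frac{\sigma R\chi(R)^m}n\ge\kappa\,x^{1-d}R^d .
\]
Put $x_0=(\kappa/\theta)^{1/(d-1)}$. If $x\le x_0$, the last inequality gives $V_\chi(R)\ge\theta R^d$. If $x\ge x_0$, then \eqref{dominate} and \eqref{vol} give
\[
V_\chi(R)\ge\Big(1-\frac{\Phi(\varepsilon_j)}{\Phi(x_0)}\Big)\theta R^d .
\]
At $R=x_da_j$ they give $V_\chi(R)\le\theta R^d$. This proves the first part of \eqref{goal}.

At $R=y_da_j$, \eqref{vol} and \eqref{CAG} give
\[
\frac{\sigma\chi(R)^m}{V_\chi(R)^{(d-1)/d}}\longrightarrow\kappa^{1/d}G(y_d)=\theta^{1/d}A(x_d)G(y_d)=C(n,d)\,\theta^{1/d}.
\]
This proves the second part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Opt}(II)]
Write $V_*=V_{\alpha,\beta}$. Its derivative is $\ell^m$, where $\ell$ is affine and increasing with $\ell(0)>0$. In particular, $V_*(R)/R^n$ is decreasing.

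For small $\varepsilon>0$, round the corner of $\min\{t,\varepsilon\ell(t)\}$. This gives an admissible $\psi\le\varepsilon\ell$ which equals $\varepsilon\ell$ on $[t_\varepsilon,\infty)$, where $t_\varepsilon\to0$ as $\varepsilon\to0$. With $\lambda=\sigma\varepsilon^m$,
\[
\lambda\big(V_*(R)-V_*(t_\varepsilon)\big)\le V_\psi(R)\le\lambda V_*(R).
\]
Fix $\delta<1/\pi$ with $(1-\pi\delta)^n\ge1-\eta/2$. For $R\ge R_0$ we have
\begin{align*}
V_\psi((1-\pi\delta)R)&\ge\Big(1-\frac\eta2-\frac{V_*(t_\varepsilon)}{V_*(R_0)}\Big)\lambda V_*(R),\\
c_n\delta^mR^n&\ge\frac{c_n\delta^mR_0^n}{V_*(R_0)}\,V_*(R).
\end{align*}
For small $\varepsilon$, both right sides are at least $(1-\eta)\lambda V_*(R)$. Lemma \ref{centers} gives the bound on $w_{M_\psi}$.

The ball about the origin of volume $\lambda v$ has radius $r_\varepsilon\to V_*^{-1}(v)$. For small $\varepsilon$ its perimeter is $\lambda\ell(r_\varepsilon)^m$, and $\ell(r_\varepsilon)^m\to I_{\alpha,\beta}(v)$. This gives the bound on $I_{M_\psi}(\lambda v)$.
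\end{proof}

\end{document}
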